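\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcounter{parno}[section]
\renewcommand{\theparno}{\thesection.\arabic{parno}}
\newcommand{\p}{\medskip\refstepcounter{parno}\noindent\textbf{\theparno}\ }

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Representations of the Polydisc Algebra: Superharmonic Operators and
the Failure of von Neumann's Inequality up to a Constant}
\author{Claude}
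\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $T=(T_1,\dots,T_d)$ is a tuple of commuting contractions on a Hilbert
space. We prove that when $d\geq4$ there need be no constant $C$ such that
$\|p(T)\|\leq C\|p\|_\infty$ for all polynomials $p$. For matrix-valued
polynomials we prove the same already for $d=3$. Thus four commuting
contractions need not determine a bounded representation of the polydisc
algebra, and three need not be similar to a triple with a commuting unitary
dilation. The examples are built from operators that are superharmonic, in
the sense of Muhly and Solel, for $d$ commuting completely positive maps.
\end{abstract}

\section{Introduction}

Suppose $T=(T_1,\dots,T_d)$ is a tuple of commuting contractions on a Hilbert
space $H$. Every polynomial $p$ in $d$ variables can be evaluated at $T$, and
the first thing to ask about the homomorphism $p\mapsto p(T)$ is whether it is
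bounded for the supremum norm $\|p\|_\infty$ over the torus $\T^d$. If it is,
then $T$ determines a representation of the polydisc algebra $A(\D^d)$, and
one may go on to ask whether this representation extends to $H^\infty(\T^d)$.
When $d=1$, von Neumann's inequality answers the first question and the
Sz.-Nagy--Foia\c{s} calculus \cite{SzNF} answers the second.

Muhly and Solel \cite{MS} solved the extension problem for the tensor algebra
of an arbitrary $W^*$-correspondence. A completely contractive representation
of such an algebra comes with a completely positive map $\Phi$. A positive
operator $Q$ is \emph{superharmonic} if $\Phi(Q)\leq Q$, and it is \emph{pure}
if, in addition, $\Phi^k(Q)\to0$ strongly. They showed that the absolutely
continuous vectors form a closed subspace. This subspace is the union of the
ranges of the intertwiners from a universal shift, and it is spanned by the
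ranges of the pure superharmonic operators. The representation extends to the
Hardy algebra exactly when the subspace is all of $H$
\cite[Theorems 4.7 and 4.11]{MS}. In particular, it extends whenever
$\Phi^k(I)\to0$.

The present paper starts from the problem of doing the same for several
commuting correspondences, of which $d$ commuting contractions are the simplest
instance. For $d=2$ the necessary dilations exist, by And\^o's theorem
\cite{Ando} and Solel's extension of it to product systems \cite{Solel}. For
$d=3$ they do not, as Parrott showed \cite{Parrott}, and von Neumann's
inequality itself fails, by the examples of Kaijser and Varopoulos \cite{Var}
and of Crabb and Davie \cite{CD}. These examples, however, only rule out the
constant $1$. The extension problem makes sense as soon as the inequality
holds with some constant. So everything depends on an old question:
\begin{quote}
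\emph{Given $d\geq3$, is there a constant $C_d$ such that
$\|p(T)\|\leq C_d\|p\|_\infty$ for all $d$-tuples $T$ of commuting
contractions and all polynomials $p$?}
\end{quote}
It is discussed in \cite[Chapter 1]{Pisier} and \cite[Chapter 5]{Paulsen}. We
write $C_d$ for the best constant, and $C_d^{cb}$ for the best constant when
$p$ is allowed to have matrix coefficients. Dixon \cite{Dixon} showed that
$C_d$ grows faster than any power of $d$. For fixed $d$, the closest earlier
work that we know is due to Hartz \cite{Hartz}. He proved that the constant for
polynomials of degree $n$ is $O((\log n)^{d-2})$, and that a uniform constant
does exist for homogeneous polynomials in three variables. (See also
\cite{HW} for recent work on the norm $\sup_T\|p(T)\|$.) As far as we know, it
has not been decided for any $d\geq3$ whether $C_d$, or even $C_d^{cb}$, is
finite. We prove that
\begin{enumerate}
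\item $C_d=\infty$ for every $d\geq4$, and
\item $C_d^{cb}=\infty$ for every $d\geq3$.
\end{enumerate}
By And\^o's theorem, the second statement is best possible. The first leaves
one case, that of scalar polynomials in exactly three variables, and we do not
settle it.

Our examples are nilpotent matrices, as are those of \cite{Parrott,Var,CD}.
The difficulty is to make a small violation of the inequality grow. Tensor
products of examples do this, but they increase the number of variables. We
work instead with Gram matrices, which are operators on the Hardy space that
are superharmonic in each variable separately, and we use the following
observation. Suppose that we have $d$ such operators of mass one, that the
$i$th annihilates the multiples of $z_i^M$, and that each of them makes the
monomials in the cube $[0,M)^d$ orthogonal to all other monomials. A monomial
can leave the cube only through one of $d$ faces, and on crossing the $i$th
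face it is lost to the $i$th operator. So a total mass of $d-1$ is enough to
carry all $d$ operators. We spend this mass on $d-1$ rescaled copies of an
earlier example, and the $d$th operator then contributes a fixed gain at no
cost.

Section \ref{sec:prelim} translates the problem into the language of
superharmonic operators. Section \ref{sec:gluing} makes the observation above
precise and turns it into a step that can be repeated. The two main theorems
are proved in Section \ref{sec:main}. In Section \ref{sec:cor} we show that the
description of the absolutely continuous subspace in \cite{MS} has no analogue
for four contractions, and we draw consequences for similarity and for the
Schur--Agler class. There we also give a second construction, which shows that
the exponent in Hartz's logarithmic bound must grow linearly with $d$.

\section{Background and Preliminaries}\label{sec:prelim}

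The facts collected here are elementary. We prove what we need and number the
paragraphs for later reference.

\p Throughout, $d\geq2$, $\N=\{0,1,2,\dots\}$, and $\eps_1,\dots,\eps_d$ is
the standard basis of $\Z^d$. Inequalities between vectors are understood
coordinatewise. We write $\cP$ for $\C[z_1,\dots,z_d]$. If $J$ is a finite set,
then $\cP_J$ is the space of rows $f=(f_s)_{s\in J}$ with entries in $\cP$, and
$\{e_s\}_{s\in J}$ is its standard basis over $\cP$. The \emph{monomials} of
$\cP_J$ are the rows $z^\lambda e_s$, $\lambda\in\N^d$. The norm of
$L^2(\T^d)$ is $\|\cdot\|_2$, and $\|f\|_2^2=\sum_s\|f_s\|_2^2$. If $P$ is a
matrix of polynomials, then $\|P\|_\infty=\max_{z\in\T^d}\|P(z)\|$.

We let $C_d(n)$ and $C_d^{cb}(n)$ be the best constants in von Neumann's
inequality for scalar and for matrix polynomials, respectively, of degree at
most $n$ in each variable. Both are nondecreasing in $d$ and in $n$.

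\p\label{par:forms} A \emph{form} on $\cP_J$ is a positive semidefinite
sesquilinear form $Q$, and we write $Q(f)$ for $Q(f,f)$. By the
Cauchy--Schwarz inequality, $Q(f+g)=Q(f)$ whenever $Q(g)=0$. We say that $Q$ is
\emph{superharmonic} if
\[
Q(z_if)\leq Q(f),\qquad f\in\cP_J,\quad 1\leq i\leq d,
\]
and that it has \emph{order} $n$ if $Q(z_i^nf)=0$ for all $i$ and $f$. A form
of order $n$ is given by a positive operator of finite rank on
$H^2(\D^d)\otimes\C^J$. If $S_1,\dots,S_d$ are the coordinate shifts, then the
form is superharmonic exactly when this operator is pure superharmonic, in the
sense of \cite{MS}, for each of the maps $X\mapsto S_i^*XS_i$.

The \emph{mass} of $Q$ is $\mass Q:=\sum_sQ(e_s)$. If $P$ is a matrix with rows
$P_\ell\in\cP_J$, we set $Q[P]:=\sum_\ell Q(P_\ell)$. The following passage
from forms to operators is standard; it underlies Agler's work \cite{Agler},
for instance.

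\begin{lemma}\label{lem:GNS}
Let $Q$ be a superharmonic form of order $n$ on $\cP_J$. Then there are
commuting nilpotent contractions $T_1,\dots,T_d$ on a finite dimensional
Hilbert space such that $Q[P]\leq\|P(T)\|^2\mass Q$ for every matrix $P$ with
rows in $\cP_J$.
\end{lemma}

\begin{proof}
Let $H$ be the quotient of $\cP_J$ by the null space of $Q$, with the inner
product given by $Q$, and write $[f]$ for the class of $f$. The space $H$ is
spanned by the classes of the monomials whose exponents are all less than $n$.
The formula $T_i[f]=[z_if]$ defines commuting contractions with $T_i^n=0$. The
column $\xi=([e_s])_{s\in J}$ satisfies $\|\xi\|^2=\mass Q$ and
$P(T)\xi=([P_\ell])_\ell$.
\end{proof}

\p\label{par:isolated} A monomial is \emph{isolated} for $Q$ if it is
$Q$-orthogonal to every other monomial. If $b$ is a linear combination of
isolated monomials, none of which occurs in $g$, then $Q(g+b)=Q(g)+Q(b)$.

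\p\label{par:inflation} We shall need to rescale a form, by a different factor
in each variable. Let $\mathbf N=(N_1,\dots,N_d)$ be a vector of positive
integers, and write $g(z^{\mathbf N})$ for $g(z_1^{N_1},\dots,z_d^{N_d})$.
Every $f\in\cP_J$ can be written uniquely as
\[
f=\sum_\sigma z^\sigma f_\sigma(z^{\mathbf N}),\qquad f_\sigma\in\cP_J,
\]
where $\sigma$ runs over the vectors with $0\leq\sigma_i<N_i$ for all $i$. The
\emph{inflation} of $Q$ is the form $Q^{\mathbf N}(f):=\sum_\sigma
Q(f_\sigma)$. At the level of operators, this is the familiar device of taking
roots by means of companion matrices.

\begin{lemma}\label{lem:inflation}
Let $Q$ be a superharmonic form of order $n$.
\begin{enumerate}
\item $Q^{\mathbf N}$ is superharmonic, and $Q^{\mathbf N}(z_i^{nN_i}f)=0$ for
all $i$ and $f$.
\item If $\phi\in\cP$ has degree less than $N_i$ in $z_i$ for every $i$, then
$Q^{\mathbf N}(\phi\,g(z^{\mathbf N}))=\|\phi\|_2^2\,Q(g)$ for all $g\in\cP_J$.
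\item Let $\lfloor\lambda/\mathbf N\rfloor$ be the vector with coordinates
$\lfloor\lambda_i/N_i\rfloor$. If $z^{\lfloor\lambda/\mathbf N\rfloor}e_s$ is
isolated for $Q$, then $z^\lambda e_s$ is isolated for $Q^{\mathbf N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $f$ by $z_i$ permutes the $f_\sigma$ and multiplies by $z_i$ those
with $\sigma_i=N_i-1$. Multiplying $f$ by $z_i^{nN_i}$ multiplies every
$f_\sigma$ by $z_i^n$. This gives (1). In (2), $f_\sigma$ is $g$ times the
coefficient of $z^\sigma$ in $\phi$. For (3), the monomials $z^\lambda e_s$ and
$z^{\lambda'}e_{s'}$ are $Q^{\mathbf N}$-orthogonal unless
$\lambda_i\equiv\lambda_i'\pmod{N_i}$ for all $i$. In that case their inner
product is
$Q(z^{\lfloor\lambda/\mathbf N\rfloor}e_s,
z^{\lfloor\lambda'/\mathbf N\rfloor}e_{s'})$.
\end{proof}

\section{Gluing Superharmonic Forms}\label{sec:gluing}

We begin with the observation described in the introduction. Fix an integer
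$M\geq1$, a subset $J_0$ of $J$, and numbers $w_s\geq0$ for $s\in J_0$. Call a
monomial $z^\lambda e_s$ \emph{low} if $s\in J_0$ and $\lambda_j<M$ for all
$j$. Let $\Pi f$ be the sum of the terms of $f$ that involve low monomials, and
put $W(f):=\sum_{s\in J_0}w_s\|f_s\|_2^2$.

\begin{lemma}\label{lem:glue}
Let $Q_1,\dots,Q_d$ be superharmonic forms on $\cP_J$. Suppose that, for each
$i$,
\begin{enumerate}
\item[(i)] $Q_i(z_i^Mf)=0$ for all $f$;
\item[(ii)] every low monomial is isolated for $Q_i$; and
\item[(iii)] $Q_i(e_s)=w_s$ for all $s\in J_0$.
\end{enumerate}
Then the form
\begin{equation}\label{eq:glue}
Q'(f):=(d-1)\,W(\Pi f)+\sum_{i=1}^dQ_i(f-\Pi f)
\end{equation}
is superharmonic.
\end{lemma}

\begin{proof}
Fix $j$ and $f$, and write $f=g+b+c$. Here $g=f-\Pi f$, $b$ is the part of
$\Pi f$ in which the exponent of $z_j$ is $M-1$, and $c$ is the rest of
$\Pi f$. Every monomial in $z_jc$ is low, and no monomial in $z_j(g+b)$ is low.
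Since $W(z_jc)=W(c)$, we have
\[
Q'(z_jf)=(d-1)W(c)+\sum_{i=1}^dQ_i(z_j(g+b)).
\]
By (iii) and superharmonicity, $Q_i(z^\lambda e_s)\leq w_s$ for $s\in J_0$. So
(ii) gives $Q_i(b)\leq W(b)$. For $i\neq j$ we conclude that
\[
Q_i(z_j(g+b))\leq Q_i(g+b)=Q_i(g)+Q_i(b)\leq Q_i(g)+W(b).
\]
For $i=j$, note that $z_jb$ is divisible by $z_j^M$. By (i),
\[
Q_j(z_j(g+b))=Q_j(z_jg)\leq Q_j(g).
\]
Adding, and using $W(b)+W(c)=W(\Pi f)$, we obtain $Q'(z_jf)\leq Q'(f)$.
\end{proof}

To use the lemma repeatedly, we need a class of forms that guarantees (ii)
after rescaling and that is preserved by the gluing. In the next definition the
last variable is deliberately exempt.

\begin{definition}\label{def:pair}
A \emph{test pair of order $n$} is a pair $(Q,P)$ such that
\begin{enumerate}
\item $Q$ is a superharmonic form on some $\cP_J$, of order $n$ and of positive
mass;
\item $z_j^ae_s$ is isolated for $Q$ whenever $j<d$, $a\in\N$ and $s\in J$; and
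\item $P$ is a matrix with rows in $\cP_J$, of degree less than $n$ in each
variable, with $\|P\|_\infty\leq1$.
\end{enumerate}
Its \emph{ratio} is $Q[P]/\mass Q$. The pair is \emph{scalar} if $P$ is
$1\times1$.
\end{definition}

For example, $Q(f)=|f(0)|^2$ and $P=1$ form a scalar test pair of order $1$ and
ratio $1$. We call it the \emph{trivial pair}. By Lemma \ref{lem:GNS}, our
objective is to produce test pairs of large ratio. The next definition lists
the data needed to pass from one pair to a better one.

\begin{definition}\label{def:pattern}
Let $m$ and $M$ be positive integers and let $I$ be a finite set with a
distinguished element $0$. An \emph{$(m,M)$-pattern} consists of elements
$h_1,\dots,h_{d-1}$ and $r_1,\dots,r_d$ of $\cP_I$ with the following
properties.
\begin{enumerate}
\item[(P1)] $\|h_i\|_2=1$, and $\kappa:=\|h_{i,0}\|_2^2$ does not depend on
$i$.
\item[(P2)] For each $i$, the entries of $r_i$, and of $h_i$ if $i<d$, have
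degree less than $m$ in $z_i$.
\item[(P3)] If $z^\mu e_t$ and $z^{\mu'}e_{t'}$ are distinct monomials that
occur in the same $h_i$, then either the last coordinate of $\mu'-\mu$ is
positive or at least two of its coordinates are positive.
\item[(P4)] If, in (P3), $t=0$, then some coordinate of $\mu'-\mu$ is at least
$M$.
\item[(P5)] $r_{i,0}$ is divisible by $z_j^M$ for every $j\neq i$.
\end{enumerate}
We write $r_i\cdot h_i:=\sum_{t\in I}r_{i,t}h_{i,t}$, and we attach to the
pattern the two numbers
\[
\theta:=\min_{i<d}\|r_i\cdot h_i\|_2^2,\qquad \eta:=\kappa\|r_{d,0}\|_2^2 .
\]
\end{definition}

\begin{proposition}\label{prop:step}
Let $(Q,P)$ be a test pair of order $n$ and ratio $\rho$. Suppose we are given
an $(m,M)$-pattern with $M=2mn$, all of whose entries have degree at most
$\Delta$ in each variable. Let $R$ be the matrix with rows $r_1,\dots,r_d$, and
put $N:=M+2\Delta+1$.
\begin{enumerate}
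\item If $\|R\|_\infty\leq1$, then there is a test pair of order $nN$ whose
ratio is at least $\theta\rho+\eta/(d-1)$.
\item If $(Q,P)$ is scalar, $I=\{0\}$, and $\sum_i|r_i|\leq1$ on $\T^d$, then
there is a scalar test pair with these properties.
\end{enumerate}
\end{proposition}

\begin{proof}
The new form will be defined on $\cP_{I\times J}$, whose basis elements we
write as $e_t\otimes e_s$. We view $f\in\cP_{I\times J}$ as a family
$(f_t)_{t\in I}$ of elements of $\cP_J$, and we put
$f\cdot h_i:=\sum_th_{i,t}f_t\in\cP_J$. Low monomials, $\Pi$ and $W$ will refer
to the integer $M$, the subset $\{0\}\times J$, and the weights
$\kappa Q(e_s)$.

\emph{The forms $Q_1,\dots,Q_d$.} For $i<d$, let $\mathbf N_i$ be the vector
whose $i$th coordinate is $2m$ and whose other coordinates are $N$. Define
\[
Q_i(f):=Q^{\mathbf N_i}(f\cdot h_i).
\]
By Lemma \ref{lem:inflation}(1), $Q_i$ is superharmonic and has order $nN$, and
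$Q_i(z_i^Mf)=0$ because $M=2mn$. By (P2) and the choice of $N$, Lemma
\ref{lem:inflation}(2) applies to the entries of $h_i$ and to $r_i\cdot h_i$.
It gives
\begin{align}
Q_i(e_t\otimes e_s)&=\|h_{i,t}\|_2^2\,Q(e_s),\label{eq:mass}\\
Q_i\bigl(r_i\otimes g(z^{\mathbf N_i})\bigr)
&=\|r_i\cdot h_i\|_2^2\,Q(g),\qquad g\in\cP_J.\label{eq:value}
\end{align}

For the last form, let $\Omega$ be the set of $\lambda\in\N^d$ with
$\lambda_d<M$ and $\lambda_j<N$ for $j<d$. Let $Q_d$ be the form for which all
monomials are isolated, with $Q_d(z^\lambda e_0\otimes e_s)=\kappa Q(e_s)$ when
$\lambda\in\Omega$, and with value $0$ at every other monomial. These values do
not increase with $\lambda$, so $Q_d$ is superharmonic. It has order $N$, and
$Q_d(z_d^Mf)=0$. All the exponents that occur in $r_{d,0}$ lie in $\Omega$, by
(P2), and so
\begin{equation}\label{eq:last}
Q_d(r_d\otimes e_s)=\eta\,Q(e_s).
\end{equation}

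\emph{Isolated monomials.} Fix $i<d$. We claim that $z^\lambda e_t\otimes e_s$
is isolated for $Q_i$ in each of the following two cases:
\begin{enumerate}
\item[(a)] $\lambda=a\eps_j$, with $j<d$ and $a\in\N$;
\item[(b)] the monomial is low.
\end{enumerate}
The row $(z^\lambda e_t\otimes e_s)\cdot h_i$ is a linear combination of the
monomials $z^{\lambda+\mu}e_s$, where $z^\mu e_t$ occurs in $h_i$. Each
coordinate of such a $\mu$ is less than the corresponding coordinate of
$\mathbf N_i$. So in case (a), $\lfloor(\lambda+\mu)/\mathbf N_i\rfloor$ is a
multiple of $\eps_j$. In case (b), $\lambda_l+\mu_l<M+\Delta<N$ for all $l$,
and so $\lfloor(\lambda+\mu)/\mathbf N_i\rfloor$ is a multiple of $\eps_i$. In
both cases, Definition \ref{def:pair}(2) and Lemma \ref{lem:inflation}(3) show
that $z^{\lambda+\mu}e_s$ is isolated for $Q^{\mathbf N_i}$.

Suppose, then, that $z^{\lambda'}e_{t'}\otimes e_{s'}$ is not $Q_i$-orthogonal
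to $z^\lambda e_t\otimes e_s$. It follows that $s'=s$ and that
$\lambda'+\mu'=\lambda+\mu$ for some monomials $z^\mu e_t$ and
$z^{\mu'}e_{t'}$ that occur in $h_i$. In particular, $\mu'-\mu\leq\lambda$. If
these two monomials were distinct, this inequality would contradict (P3) in
case (a) and (P4) in case (b). Thus $\mu'=\mu$ and $t'=t$, and therefore
$\lambda'=\lambda$. This proves the claim.

\emph{The glued form.} By case (b), equation \eqref{eq:mass} and (P1), the
forms $Q_1,\dots,Q_d$ satisfy the hypotheses of Lemma \ref{lem:glue}. Let $Q'$
be the superharmonic form \eqref{eq:glue}. It has order $nN$. Every low
monomial is isolated for $Q'$, and so is every monomial that is isolated for
all the $Q_i$. By case (a), $Q'$ satisfies Definition \ref{def:pair}(2).
Further,
\[
Q'(e_t\otimes e_s)=\sum_{i<d}\|h_{i,t}\|_2^2\,Q(e_s)
\]
for all $t$ and $s$. For $t\neq0$ this is \eqref{eq:mass}, and for $t=0$ both
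sides equal $(d-1)\kappa Q(e_s)$. Consequently,
\begin{equation}\label{eq:newmass}
\mass Q'=(d-1)\mass Q.
\end{equation}

\emph{The new polynomial.} In case (1), let $P'$ be the matrix whose rows are
$r_i\otimes P_\ell(z^{\mathbf N_i})$, for $i<d$ and all $\ell$, together with
$r_d\otimes e_s$, for $s\in J$. Then
\[
P'=\operatorname{diag}\bigl(P(z^{\mathbf N_1}),\dots,
P(z^{\mathbf N_{d-1}}),I_J\bigr)\,(R\otimes I_J),
\]
so $\|P'\|_\infty\leq1$. The degree of $P'$ in each variable is at most
$(n-1)N+\Delta<nN$. By (P5), $\Pi$ annihilates every row of $P'$, and so $Q'$
dominates each $Q_i$ on these rows. From \eqref{eq:value} and \eqref{eq:last}
we obtain
\begin{equation}\label{eq:newvalue}
Q'[P']\geq(d-1)\,\theta\,Q[P]+\eta\mass Q.
\end{equation}
Dividing by \eqref{eq:newmass} proves (1).

In case (2), take instead the sum of these rows,
\[
P':=\sum_{i<d}r_i\,P(z^{\mathbf N_i})+r_d.
\]
Then $\|P'\|_\infty\leq1$, the degree bound is the same, and $\Pi P'=0$. By
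(P5), every summand other than the $i$th is divisible by $z_i^M$, and so it is
null for $Q_i$. Hence $Q_i(P')$ is the value of $Q_i$ at the $i$th summand, and
\eqref{eq:newvalue} holds again.
\end{proof}

\section{Three Contractions and Four Contractions}\label{sec:main}

It remains to find patterns for which $\theta$ is equal to $1$, or is as close
to $1$ as we please, while $\eta$ stays away from $0$. With matrix
coefficients, there is such a pattern made of monomials.

\begin{theorem}\label{thm:three}
For every $k\geq0$ there are three commuting nilpotent contractions
$T_1,T_2,T_3$ on a finite dimensional Hilbert space, and a matrix polynomial
$P$ of degree less than $21^{2^k}$ in each variable, such that
\[
\|P\|_\infty\leq1\qquad\text{and}\qquad\|P(T)\|^2\geq1+\frac{k}{18}.
\]
Consequently, $C_3^{cb}(n)\geq c\sqrt{\log\log n}$ for some $c>0$ and all large
$n$, and $C_d^{cb}=\infty$ for all $d\geq3$.
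\end{theorem}

\begin{proof}
Let $d=3$, $I=\{0,1,2,3\}$ and $M\geq1$. Put
\begin{gather*}
x_0=(1,1,1),\quad x_1=(M+1,2,0),\quad x_2=(2,M+1,0),\quad x_3=(0,0,M+1),\\
y_1=(2,M+1,M+1),\quad y_2=(M+1,2,M+1),\quad y_3=(M+1,M+1,1),
\end{gather*}
and let
\[
(u_{it})_{1\leq i\leq3,\ 0\leq t\leq3}=\frac1{\sqrt3}
\begin{pmatrix}1&0&1&1\\1&1&0&-1\\1&-1&-1&0\end{pmatrix}.
\]
The rows of this matrix are orthonormal, and $u_{ii}=0$. Since $y_i\geq x_t$
whenever $t\neq i$, we may define polynomials by
\[
r_{i,t}:=u_{it}z^{y_i-x_t}\quad(i=1,2,3),\qquad
h_{i,t}:=u_{it}z^{x_t}\quad(i=1,2).
\]
We check that they form a $(3,M)$-pattern. Condition (P1) holds with
$\kappa=1/3$, and (P2) is clear. The exponents in $h_1$ are $x_0,x_2,x_3$, and
\[
x_2-x_0=(1,M,-1),\quad x_0-x_3=(1,1,-M),\quad x_2-x_3=(2,M+1,-M-1).
\]
Each of these has two positive coordinates, and its negative has a positive
last coordinate. The same holds for $h_2$, on interchanging the first two
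variables. This gives (P3). For $t\neq0$ the $t$th coordinate of $x_t-x_0$ is
$M$, which gives (P4). For $j\neq i$ the $j$th coordinate of $y_i-x_0$ is $M$,
which gives (P5).

On $\T^3$, the matrix $R$ is $(u_{it})$ multiplied on both sides by diagonal
unitaries, so $\|R\|_\infty=1$. Since $r_i\cdot h_i=z^{y_i}$, we have
$\theta=1$. Also $\eta=1/9$, and we may take $\Delta=M+1$.

Proposition \ref{prop:step}(1), with $M=6n$, now converts a test pair of order
$n$ and ratio $\rho$ into one of order $n(18n+3)\leq21n^2$ and ratio at least
$\rho+1/18$. Starting from the trivial pair, we reach after $k$ steps a pair
whose order $n$ satisfies $21n\leq21^{2^k}$ and whose ratio is at least
$1+k/18$. Lemma \ref{lem:GNS} completes the proof.
\end{proof}

In that proof the $r_i$ were kept apart by the orthogonality of the rows of a
matrix. Scalar polynomials have to be kept apart by having nearly disjoint
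supports on the torus. A fourth variable gives us room to arrange this.

\begin{theorem}\label{thm:four}
There is an absolute constant $C$ with the following property. For every
$k\geq0$ there are four commuting nilpotent contractions $T_1,\dots,T_4$ on a
finite dimensional Hilbert space, and a scalar polynomial $p$ of degree less
than $\exp(C2^k)$ in each variable, such that
\[
\|p\|_\infty\leq1\qquad\text{and}\qquad\|p(T)\|^2\geq1+\frac k4.
\]
Consequently, $C_4(n)\geq c\sqrt{\log\log n}$ for some $c>0$ and all large $n$,
and $C_d=\infty$ for all $d\geq4$.
\end{theorem}

The proof rests on the following lemma.

\begin{lemma}\label{lem:four}
Let $d=4$ and let $q\geq7$ be an integer. There is an integer $m\leq2q^6$ such
that, for every $M\geq1$, there is an $(m,M)$-pattern with $I=\{0\}$, of degree
at most $4mM$ in each variable, for which
\[
\sum_{i=1}^4|r_i|\leq1\ \text{ on }\T^4,\qquad
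\theta\geq1-\frac6q,\qquad\eta\geq1-\frac6q.
\]
\end{lemma}

\begin{proof}
Put $L=q^2$, $B=q^3$ and $m=B^2+2L(B+1)$. On the circle, let
\[
g(\zeta)=\Bigl|\frac{1+\zeta}2\Bigr|^{2L},\qquad
F(\zeta)=B^{-1/2}\sum_{a=0}^{B-1}\zeta^a.
\]
Then $g$ is a trigonometric polynomial of degree $L$ with $0\leq g\leq1$. The
Fourier coefficients of $g^2$ are nonnegative, sum to $1$, and vanish outside
$[-2L,2L]$. Those of the Fej\'er kernel $|F|^2$ are $(1-|a|/B)_+$. Hence
\begin{equation}\label{eq:bumps}
\int_\T g=4^{-L}\binom{2L}L\leq\frac1q,\qquad
\int_\T g^2|F|^2\geq1-\frac{2L}B=1-\frac2q.
\end{equation}

For $i\in\{1,2,3\}$, we read $i-1$, $i+1$ and $i+2$ cyclically in $\{1,2,3\}$,
and we define
\[
\alpha_i:=B(\eps_i+M\eps_{i+2}-M\eps_4),\qquad
\beta_i:=\eps_i+M\eps_{i+1}-M\eps_{i+2}-\eps_4.
\]
With the coordinates listed in the order $i,\,i+1,\,i+2,\,4$, this says that
\begin{align*}
\alpha_i&=B\,(1,\,0,\,M,\,-M),\\
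\beta_i&=(1,\,M,\,-M,\,-1),\\
\alpha_{i-1}&=B\,(0,\,M,\,1,\,-M).
\end{align*}
The determinant formed from the first three coordinates is $B^2(M+2M^2)\neq0$.
So $z^{\alpha_i}$, $z^{\beta_i}$ and $z^{\alpha_{i-1}}$ are independent,
uniformly distributed random variables on $\T^4$.

\emph{The polynomials $h_i$.} Let
$h_i:=z^{\nu_i}F(z^{\alpha_i})F(z^{\beta_i})$, where $\nu_i\in\N^4$ is the
smallest exponent that makes this a polynomial. By independence,
$\|h_i\|_2=1$, so (P1) holds with $\kappa=1$. The degree of $h_i$ is less than
$B^2$ in $z_i$ and at most $B^2M$ in the other variables.

The difference of two distinct exponents of $h_i$ has the form
\[
a\alpha_i+b\beta_i=\bigl(aB+b,\ bM,\ (aB-b)M,\ -aBM-b\bigr),
\]
where $|a|,|b|<B$ and $(a,b)\neq(0,0)$. There are four cases.
\begin{itemize}
\item If $a>0$, the first entry is positive and the third is at least $M$.
\item If $a<0$, the last entry is at least $BM-(B-1)\geq M$.
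\item If $a=0$ and $b>0$, the first entry is positive and the second is at
least $M$.
\item If $a=0$ and $b<0$, the last entry is positive and the third is at least
$M$.
\end{itemize}
In every case (P3) and (P4) hold.

\emph{The polynomials $r_i$.} Define nonnegative trigonometric polynomials by
\begin{align*}
\psi_i&:=g(z^{\alpha_i})\,g(z^{\beta_i})\,\bigl(1-g(z^{\alpha_{i-1}})\bigr),
\qquad i=1,2,3,\\
\psi_4&:=\prod_{i=1}^3\bigl(1-g(z^{\beta_i})\bigr).
\end{align*}
We claim that $\psi_1+\dots+\psi_4\leq1$. Fix $z\in\T^4$ and choose six
independent events $U_i,V_i$, $i=1,2,3$, with probabilities $g(z^{\alpha_i})$
and $g(z^{\beta_i})$. For $i\leq3$, $\psi_i(z)$ is the probability of
$(U_i\cap V_i)\setminus U_{i-1}$, while $\psi_4(z)$ is the probability that no
$V_i$ occurs. Of any two elements of $\{1,2,3\}$, one is the successor of the
other, so these four events are pairwise disjoint. This proves the claim.

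For each $i\leq4$, the exponents of $z_i$ in $\psi_i$ have absolute value at
most $L(B+1)$. For $i\leq3$ this uses the fact that the $i$th coordinate of
$\alpha_{i-1}$ is zero. All the exponents in $\psi_i$ have absolute value at
most $3LBM$. Thus
\[
r_i:=\psi_i\,z_i^{L(B+1)}\prod_{j\neq i}z_j^{M+3LBM},\qquad i=1,2,3,4,
\]
is a polynomial, (P2) and (P5) hold, and all degrees are at most $4mM$. Also
$\sum_i|r_i|=\sum_i\psi_i\leq1$ on $\T^4$.

Finally, by independence and \eqref{eq:bumps}, for $i\leq3$ we have
\[
\|r_ih_i\|_2^2=\Bigl(\int_\T g^2|F|^2\Bigr)^2\int_\T(1-g)^2
\geq\Bigl(1-\frac2q\Bigr)^2\Bigl(1-\frac1q\Bigr)^2\geq1-\frac6q.
\]
Since $\psi_4\geq1-\sum_ig(z^{\beta_i})$, we also have
$\eta=\|\psi_4\|_2^2\geq(1-3/q)^2\geq1-6/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
We construct scalar test pairs of order $n_k$ and ratio at least $1+k/4$,
starting from the trivial pair. Given the $k$th pair, take $q=q_k:=18k+96$ and
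$M=2mn_k$ in Lemma \ref{lem:four}. Proposition \ref{prop:step}(2) yields a
scalar test pair whose ratio is at least
\[
\Bigl(1-\frac6q\Bigr)\Bigl(1+\frac k4+\frac13\Bigr)
=\Bigl(1-\frac6q\Bigr)\frac q{72}=1+\frac{k+1}4.
\]
Here $N\leq10mM=20m^2n_k$, and so $n_{k+1}\leq80q_k^{12}n_k^2$. Because
$\sum_k2^{-k}\log(80q_k^{12})$ converges, the sequence $2^{-k}\log n_k$ is
bounded. Lemma \ref{lem:GNS} completes the proof.
\end{proof}

\section{Further Corollaries and Examples}\label{sec:cor}

\subsection{Absolute Continuity and Intertwiners}

Let $T$ be a $d$-tuple of commuting contractions on $H$. In analogy with
\cite{MS}, call $h\in H$ \emph{absolutely continuous} if the functional
$p\mapsto\langle p(T)h,h\rangle$ extends to a weak-$*$ continuous functional on
$H^\infty(\T^d)$. An \emph{intertwiner} from a tuple $V$ to $T$ is a bounded
operator $X$ such that $XV_i=T_iX$ for all $i$. For a single correspondence,
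the absolutely continuous vectors form a closed subspace, which is the union of
the ranges of the intertwiners from the shift \cite[Theorem 4.7]{MS}. For four
contractions, neither set need be closed, even under the strongest purity
hypothesis.

\begin{corollary}\label{cor:ac}
There are commuting contractions $T_1,\dots,T_4$ on a separable Hilbert space
$H$ with the following properties.
\begin{enumerate}
\item $T_i^k\to0$ and $T_i^{*k}\to0$ strongly. Thus the identity is pure
superharmonic for each of the maps $X\mapsto T_iXT_i^*$.
\item The map $p\mapsto p(T)$ is not bounded. In particular, $T$ determines no
bounded representation of $A(\D^4)$ or of $H^\infty(\T^4)$.
\item A dense subspace of $H$ consists of vectors that are absolutely
continuous and lie in the range of an intertwiner from the coordinate shifts on
$H^2(\D^4)$.
\item Some vector in $H$ is not absolutely continuous and lies in the range of
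no intertwiner from any four commuting isometries.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $T$ be the direct sum of the tuples in Theorem \ref{thm:four}. The summands
are nilpotent, which gives (1), and (2) is immediate. If $h$ belongs to the
algebraic direct sum, then $p(T)h$ depends on only finitely many coefficients
of $p$. So $h$ is absolutely continuous, and $p\mapsto p(T)h$ extends to an
intertwiner on $H^2(\D^4)$ that sends $1$ to $h$. This proves (3).

Suppose that $p\mapsto\langle p(T)h,h\rangle$ were bounded for every $h$. Then
polarization and two applications of the uniform boundedness principle would
contradict (2). So there is an $h$ for which this functional is unbounded, and
$h$ is not absolutely continuous. Commuting isometries $V_1,\dots,V_4$ extend
to commuting unitaries \cite[Proposition I.6.2]{SzNF}, and so
$\|p(V)\|\leq\|p\|_\infty$. If $h=Xv$ for an intertwiner $X$ from $V$, then
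$\|p(T)h\|=\|Xp(V)v\|\leq\|X\|\,\|v\|\,\|p\|_\infty$, which is impossible.
\end{proof}

\subsection{Similarity and the Schur--Agler Class}

Parrott's example shows that And\^o's theorem does not extend to three
contractions. The next corollary shows that it does not extend even up to
similarity.

\begin{corollary}
There are three commuting contractions $T_1,T_2,T_3$ on a separable Hilbert
space such that, for every invertible operator $X$, the triple
$(XT_iX^{-1})_{i=1}^3$ has no commuting unitary dilation.
\end{corollary}

\begin{proof}
Take the direct sum of the triples in Theorem \ref{thm:three}. A commuting
unitary dilation of $(XT_iX^{-1})$ would give
$\|P(T)\|\leq\|X\|\,\|X^{-1}\|\,\|P\|_\infty$ for all matrix polynomials $P$.
\end{proof}

The \emph{Schur--Agler norm} of a holomorphic function $f$ on $\D^d$ is the
supremum of $\|f(T)\|$ over all tuples of commuting strict contractions. Agler
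\cite{Agler} proved that it is at most $1$ if and only if there are positive
semidefinite kernels $K_i$ such that
\[
1-f(z)\overline{f(w)}=\sum_{i=1}^d(1-z_i\overline{w_i})K_i(z,w).
\]

\begin{corollary}
The functions of infinite Schur--Agler norm contain a dense $G_\delta$ subset
of $A(\D^4)$. No nonzero multiple of such a function has a decomposition of
Agler's form.
\end{corollary}

\begin{proof}
Let $T^{(k)}$ be the $k$th tuple in Theorem \ref{thm:four}. It is nilpotent, so
$f\mapsto f(T^{(k)})$ is a bounded map on $A(\D^4)$, and
$f(rT^{(k)})\to f(T^{(k)})$ as $r\uparrow1$. The norms of these maps tend to
infinity. By the Banach--Steinhaus theorem, $\sup_k\|f(T^{(k)})\|=\infty$ for
all $f$ in a dense $G_\delta$ set.
\end{proof}

\subsection{Growth in Many Variables}

The constants in Section \ref{sec:main} grow very slowly. With more variables,
a different superharmonic form gives powers of the logarithm. This should be
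compared with Hartz's upper bound $C_d(n)=O((\log n)^{d-2})$. The random choice
in the proof follows the method of Salem, Zygmund and Kahane
\cite[Chapter 6]{Kahane}, which also lies behind the estimates in
\cite{Var,Dixon}.

\begin{theorem}
For every $\ell\geq4$ there is a constant $c_\ell>0$ such that, for all large
$n$,
\[
C_{2\ell}(n)\geq c_\ell\Bigl(\frac{\log n}{\log\log n}\Bigr)^{(\ell-3)/2}.
\]
\end{theorem}

\begin{proof}
Write the variables as $z_1,\dots,z_\ell,w_1,\dots,w_\ell$. Let $L\geq2$, let
$\Lambda$ be the set of $k\in\N^\ell$ with $k_1+\dots+k_\ell=L$, and put
$S=|\Lambda|$, $B=S^4$ and $\gamma_k=(B^{k_1},\dots,B^{k_\ell})$. Observe that
\begin{equation}\label{eq:antichain}
\gamma_k\leq(B-1)\gamma_{k'}\quad\text{implies}\quad k\leq k',
\quad\text{and hence}\quad k=k'.
\end{equation}
Given numbers $\chi_k\in\T$, let $\mu_k$ be normalized Haar measure on the
coset $\{u\in\T^\ell\mid u^{\gamma_k}=\chi_k\}$. Its Fourier coefficients
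vanish off $\Z\gamma_k$.

For a polynomial $f$ and $\delta\in\N^\ell$, let $f_\delta$ be the sum of the
terms of $f$ in the monomials $z^\alpha w^\beta$ with $\alpha+\beta=\delta$.
Put
\[
Q_\delta(f):=\int|f_\delta(u,1)|^2\,d\mu_k(u)\qquad
\text{if }\delta\leq(B-1)\gamma_k,
\]
and put $Q_\delta:=0$ if there is no such $k$. This is well defined. Indeed, if
two different indices qualify, then \eqref{eq:antichain} shows that neither
satisfies $\gamma_k\leq\delta$, and both integrals equal $\|f_\delta\|_2^2$.
An index that qualifies for $\delta+\eps_i$ also qualifies for $\delta$.
Therefore $Q_{\delta+\eps_i}(z_if)$ and $Q_{\delta+\eps_i}(w_if)$ are at most
$Q_\delta(f)$. Thus $Q:=\sum_\delta Q_\delta$ is a superharmonic form of finite
order and mass $1$. Let
\[
p:=\sum_{k\in\Lambda}\frac1B\sum_{a=0}^{B-1}
\overline{\chi_k}^{\,a}z^{a\gamma_k}w^{(B-1-a)\gamma_k}.
\]
The $k$th summand is $p_\delta$ for $\delta=(B-1)\gamma_k$, and
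$p_\delta(u,1)=1$ on the support of $\mu_k$. Hence $Q(p)=S$.

We now choose the $\chi_k$ so that $\|p\|_\infty$ is small. With
$D(\zeta)=B^{-1}\sum_{a<B}\zeta^a$, we have $\|p\|_\infty\leq\max_u\Gamma(u)$,
where
\[
\Gamma(u):=\sum_{k\in\Lambda}|D(\overline{\chi_k}u^{\gamma_k})|,
\qquad u\in\T^\ell.
\]
Let the $\chi_k$ be independent and uniformly distributed. For fixed $u$, the
terms $\xi_k$ of this sum are independent, take values in $[0,1]$, and have
mean at most $B^{-1/2}=S^{-2}$. By convexity,
$\mathbb E\,S^{\xi_k}\leq1+S\,\mathbb E\,\xi_k\leq1+1/S$. So $\Gamma(u)>A$ with
probability at most $eS^{-A}$.

The function $\Gamma$ has Lipschitz constant at most $SB^{L+1}$ in the argument
of each $u_i$. Hence its maximum exceeds by at most $1$ its maximum over the
points whose coordinates are roots of unity of order dividing
$4\ell SB^{L+1}$. There are $(4\ell)^\ell S^{\ell(4L+5)}$ such points. If we
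take $A=\ell(4L+5)+A_\ell$, where $2^{A_\ell}>e(4\ell)^\ell$, then some choice
of the $\chi_k$ gives $\|p\|_\infty\leq A+1=O(L)$.

By Lemma \ref{lem:GNS}, $C_{2\ell}(B^{L+1})\geq\sqrt S/(A+1)$. Since
$S\geq L^{\ell-1}/(\ell-1)!$ and $\log B^{L+1}=O(L\log L)$, the theorem
follows.
\end{proof}

\begin{remark}
The one constant that remains undetermined is $C_3$. By Proposition
\ref{prop:step}(2), to prove that it is infinite it would be enough to have an
analogue of Lemma \ref{lem:four} in three variables, but we have not found one.
If $C_3$ is finite, then by Theorem \ref{thm:three} every triple of commuting
contractions determines a bounded representation of $A(\D^3)$, and yet some of
these representations are not completely bounded. We do not know which
alternative holds.
\end{remark}

\end{document}
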